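# Finite-time collapse in the planar Keller–Segel–Navier–Stokes system, and a universal bound on the Keller–Segel blow-up rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional parabolic–elliptic Keller–Segel system, coupled to the Navier–Stokes equations by buoyancy, has solutions that blow up in finite time for every mass above $8\pi$. This holds for every viscosity, gravity field and initial velocity, and for an open set of densities without symmetry. The main tool is an a priori estimate that also applies without fluid. It shows that every nonnegative solution of the Keller–Segel equation on $\mathbb R^2$ that blows up at time $T_*$ satisfies
$$\|n(t)\|_\infty\le (T_*-t)^{-1}e^{C\sqrt{|\log (T_*-t)|}}$$
near $T_*$. This is sharp up to the value of $C$.

## 1. Introduction

We consider
$$\partial_t n+\operatorname{div}(nu)=\Delta n-\operatorname{div}(n\nabla c),\qquad -\Delta c+\gamma c=n, \tag{KS}$$
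$$\partial_t u+u\cdot\nabla u+\nabla p=\nu\Delta u+n\,\mathbf g,\qquad \operatorname{div}u=0, \tag{NS}$$
where $\nu>0$ and $\mathbf g$ is a bounded vector field, for instance constant gravity.

The domain $\Omega$ is the plane, the cylinder $\mathbb R\times\mathbb T$, a flat torus, or a smooth bounded planar domain. In the last case $n,c$ satisfy Neumann conditions and $u=0$ on $\partial\Omega$. We take $\gamma>0$, but also allow $\gamma=0$ in two cases:

- on $\mathbb R^2$, with $\nabla c=K*n$ and $K(x)=-x/(2\pi|x|^2)$;
- on a torus or bounded domain, with $-\Delta c=n-\bar n$.

The data are $0\le n_0\in L^1\cap L^\infty$ and a divergence-free $u_0\in H^2\cap H^1_0$. Standard local theory gives a unique maximal solution on $[0,T_*)$. It conserves mass, and it continues as long as $\|n\|_\infty+\|u\|_\infty$ stays bounded.

### Previous results

**With fluid.** Wang, Wei and Zhang [WWZ] proved global existence on $\mathbb R^2$, with $\gamma=0$, for mass at most $8\pi$. Above $8\pi$, the known results for planar buoyant flows concern suppression of blow-up. Hu, Kiselev and Yao [HKY] showed that with Darcy's law in a channel, arbitrarily weak buoyancy makes all solutions global. For viscous flows, Hu [H] and Hu and Kiselev [HK] proved suppression when the buoyancy is large in terms of the data.

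Blow-up was known for a prescribed flow (Winkler [Wi]), for radial solutions with the force $n\nabla c$ (Gong and He [GH]), and in three dimensions (Li and Zhou [LZ]). For the planar problem with gravity there was numerical evidence (Lorz [L]) but, to my knowledge, no proof.

Cui, Wang and Wang [CWW] studied the three-dimensional system near the Couette flow, with gravity across the stream, and conjectured that the critical mass is $16\pi^2$. With Wei [CWWW], they obtained this threshold in a periodic box when the force points along the stream. In that case the fluid drops out of the density equation for streamwise-independent data.

**Without fluid.** Herrero and Velázquez [HV] constructed solutions with
$$\|n(t)\|_\infty=(T_*-t)^{-1}e^{(\sqrt2+o(1))\sqrt{|\log(T_*-t)|}};$$
see [RS, CGMN1] for stability and the exact rate. Mizoguchi [M] proved that all nonnegative radial blow-up solutions have this rate; see also [BC].

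Without symmetry, blow-up is known to be of type II [NaS], and to concentrate multiples of $8\pi$ by a theorem of Suzuki (see the account in [CGMN2]). I know of no earlier general upper bound on the rate. Two examples limit what can be true. Colliding bubbles change the constant $\sqrt2$ [CGMN2], and sign-changing solutions can blow up faster than any given power [CGMN1].

### New results

Fix $M\ge M_*>8\pi$ and $\Lambda_*\ge1$. If $\partial\Omega\ne\emptyset$, also fix a compact set $\Omega_0\subset\Omega$. We call $n_0\ge0$ *$R$-concentrated* if, for some $x_0\in\Omega$,
$$\int_\Omega n_0\le M,\qquad \int_{B(x_0,R)}n_0\ge M_*,\qquad n_0\le\Lambda_* R^{-2},$$
and, when $\partial\Omega\neq\emptyset$, also $n_0\le\Lambda_*$ outside $\Omega_0$. For suitable constants and small $R$, this includes $R^{-2}f((x-x_0)/R)$ for any bounded, compactly supported $f\ge0$ of mass above $8\pi$, together with all nearby data.

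**Theorem 1.** Fix $\Omega,\gamma,\nu,\mathbf g,u_0$.

(i) There are $R_0,C>0$ such that, for $R\le R_0$, every solution of (KS)–(NS) with $R$-concentrated $n_0$ blows up at a time $T_*\le CR^2$. For $t$ near $T_*$,
$$\frac1{T_*-t}\le\|n(t)\|_\infty\le\frac{e^{C\sqrt{|\log(T_*-t)|}}}{T_*-t}. \tag{1.1}$$

(ii) If $\partial\Omega=\emptyset$ and $\int n_0<8\pi$, the solution is global.

Thus the critical mass is exactly $8\pi$ on the plane, the cylinder and the torus. On $\mathbb R^2$ with $\gamma=0$, part (ii) is contained in [WWZ].

**Theorem 2.** Let $\Omega=\mathbb R^2$, $\gamma=0$ and $u=0$. Every solution of (KS) with $0\le n_0\in L^1\cap L^\infty$ that blows up at a finite time $T_*$ satisfies (1.1) for $t$ near $T_*$. The constant $C$ depends only on the mass.

No symmetry is assumed, and any number of bubbles may form or collide.

Theorem 1(i) comes from a general principle that does not use incompressibility.

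**Theorem 3.** Fix $\sigma\in(0,\frac12)$ and $U,T_0>0$. There are $R_0,C>0$ with the following property. Let $n$ solve (KS) on $[0,T_*)$ with $R$-concentrated data, $R\le R_0$. Suppose the drift $u\in C([0,T_*);L^\infty)$ is tangent to $\partial\Omega$ and satisfies
$$\|u(t)\|_\infty\le U\Big(1+\sup_{t'\le t}\|n(t')\|_\infty\Big)^\sigma\qquad\text{for }t<\min(T_*,T_0). \tag{1.2}$$
Then $T_*\le CR^2$, and the upper bound in (1.1) holds near $T_*$.

The range of $\sigma$ is sharp. The drift $u=-\nabla c$ satisfies (1.2) with $\sigma=\frac12$ and turns (KS) into the heat equation.

**Corollary 4.** Consider the system of [CWW], namely (KS)–(NS) on $\mathbb T\times\mathbb R\times\mathbb T$ with $|\mathbb T|=2\pi$, $\gamma=\nu=1$ and $\mathbf g=(0,1,0)$. For every mass above $16\pi^2$ there is a smooth density whose solution with initial velocity $(Ay,0,0)$ blows up for every $A$, at a time independent of $A$. Among $x$-independent densities with this initial velocity, $16\pi^2$ is the exact threshold.

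This proves the blow-up half of the conjecture in [CWW]. Global existence below $16\pi^2$ for $x$-dependent data is not addressed here.

### Idea of the proof

The usual virial argument needs control of $u$, and the mass does not bound $\|u\|_\infty$. Heuristically, a core of width $\lambda$ sinks at speed $\log(1/\lambda)$, so it could leave behind the excess mass that it needs in order to collapse. We therefore have to bound the collapse from above before we can show that it happens.

Two maximum principles in the centre and the scale (§3) control the excess over $8\pi$, and locate a core of mass nearly $8\pi$ when $n$ is large. We then follow this core backward in time using four explicit moments (§4). We show that an abnormally thin core was already abnormally thin at time $0$, which contradicts the bound on the data.

The symmetrized weak formulation and localized moments go back to [SS, N], and §3 is related in spirit to Wei's monotonicity formulas [We]. The subcritical scaling of viscous buoyancy was exploited in [LZ].

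## 2. Preliminaries

In §§2–5, $u$ is continuous in time with values in $L^\infty$. A *solution* is a nonnegative mild solution of (KS) of mass at most $M$, continuous in $L^1$ and bounded on compact time intervals.

Fix $d>0$, small enough that discs of radius $2d$ embed if $\Omega$ is a cylinder or torus. The Green function of the equation for $c$ has gradient $O(1+|x-x'|^{-1})$. For $x$ at distance at least $d$ from $\partial\Omega$, this gradient differs from $K(x-x')$ near the diagonal by a bounded function. Hence, if $B(a,2d)\subset\Omega$, then on $B(a,d)$
$$u+\nabla c=K*(n1_{B(a,2d)})+b,\qquad |b|\le V(t):=\|u(t)\|_\infty+V_0,$$
where $V_0=V_0(\Omega,\gamma,d,M)\ge1$. For Theorem 2 we take instead $d=\infty$ and $V_0=0$.

Given a centre $a$ and a squared length $s$, put
$$y=\frac{x-a}{\sqrt s},\qquad r=|y|,\qquad \rho(y)=s\,n(t,x)1_{B(a,2d)}(x),\qquad\langle f\rangle=\int f\rho\,dy .$$
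We write $B_r=B(0,r)$ and $\langle f\rangle_E=\langle f1_E\rangle$. Double integrals are taken against $\rho\otimes\rho$, and in them both $x$ and $y$ denote rescaled variables.

Let $a(t),s(t)$ be $C^1$, and let $f\in C^{1,1}_c$ be supported in $r\le d/\sqrt s$. Testing the equation and symmetrizing gives
$$s\frac d{dt}\langle f\rangle=\langle\Delta f\rangle-\frac1{4\pi}\iint\Gamma_f+\Big\langle\Big(\beta-\alpha-\frac{\dot s}2y\Big)\cdot\nabla f\Big\rangle, \tag{2.1}$$
where
$$\Gamma_f(x,y)=\frac{(\nabla f(x)-\nabla f(y))\cdot(x-y)}{|x-y|^2},\qquad \beta=\sqrt s\,b,\qquad\alpha=\sqrt s\,\dot a .$$
With $\varphi(y)=(1-|y|^2)_+^4$, define the local mass
$$m(a,s,t)=\int_\Omega n(t,x)\,\varphi\Big(\frac{x-a}{\sqrt s}\Big)dx .$$

**Lemma 2.1.** There are $m_1,c_1\in(0,1)$, depending only on $\Omega,\gamma,M$, with the following property. Let $N=\sup_{[0,t_1]}\|n\|_\infty$. Suppose $N\ge\max(1,3\|n_0\|_\infty)$ and $\|u\|_\infty^2\le N$ on $[0,t_1]$. Then $m(a,c_1/N,t)\ge m_1$ for some $a$ and some $t\le t_1$.

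*Proof.* We have $|u+\nabla c|\le C\sqrt N$. Put $\ell=c_1/N$. Choose $t'\le t_1$ with $\|n(t')\|_\infty\ge\frac34N$, and let $t=\max(0,t'-\ell)$. Duhamel's formula gives
$$\tfrac34N\le\|e^{(t'-t)\Delta}n(t)\|_\infty+C\sqrt\ell\,N^{3/2}.$$
For small $c_1$ the last term is at most $N/4$. This excludes $t=0$. The Gaussian bound on the heat kernel then gives $N/2\le C\ell^{-1}\sup_am(a,\ell,t)$. ∎

When there is a boundary we use the condition
$$\int_{\{\operatorname{dist}(x,\partial\Omega)<4d\}}n(t)<m_1. \tag{B}$$
It is void otherwise. Under (B), a disc of radius at most $d$ and mass at least $m_1$ has its centre at distance at least $3d$ from $\partial\Omega$. So (2.1) is available at every centre used below.

## 3. Two maximum principles

**Lemma 3.1.** Let $B(a,2d)\subset\Omega$, $s\le d^2$ and $\mu=\langle r^2\rangle_{B_1}$. Then
$$\Big|s\,\partial_tm-\frac2\pi m(m-8\pi)\Big|\le C\big(\mu+|\langle\nabla\varphi\rangle|\big)+sV^2. \tag{3.1}$$
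In particular, if $\nabla_am=0$, then
$$\Big|s\,\partial_tm-\frac2\pi m(m-8\pi)\Big|\le C_1\big(m(a,4s,t)-m(a,s,t)\big)+sV^2. \tag{3.2}$$
The constants depend only on $M$.

*Proof.* Apply (2.1) to $\varphi$ with $a,s$ fixed. We have $\langle1\rangle_{B_1}=m+O(\mu)$ and $\langle\Delta\varphi\rangle=-16m+O(\mu)$.

On $B_1\times B_1$ we have $\Gamma_\varphi=-8+O(|x|^2+|y|^2)$, which contributes $\frac2\pi m^2+O(\mu)$. For $|x|<1\le|y|$,
$$\Gamma_\varphi=-\nabla\varphi(x)\cdot y/|y|^2+O(|x|^2).$$
This is Taylor's formula when $|x|\le\frac12$, and otherwise follows from $|\nabla\varphi(x)|\le C|x-y|$. These pairs contribute $O(|\langle\nabla\varphi\rangle|+\mu)$.

The drift term is at most $C\sqrt s\,V\sqrt\mu\le sV^2+C\mu$. This proves (3.1). For (3.2), note that $\varphi(y/2)-\varphi(y)\ge cr^21_{B_1}$. ∎

Fix $\theta\in(0,\frac12]$ with $C_1(4^\theta-1)\le1$, and set
$$c_0=M^{-1/\theta},\qquad P(t)=\sup_{a,\ s\le d^2}\frac{(m(a,s,t)-8\pi)_+^{1/\theta}}s .$$
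Only scales $s\ge8/\|n(t)\|_\infty$ matter, so $P$ is finite and continuous. The next lemma shows that $1/(c_0P)$ bounds the remaining lifetime.

**Lemma 3.2.** Suppose that (B) and $V^2\le c_0P$ hold on $[t_0,t_1]$, and that $P(t_0)>4/(c_0d^2)$. Then
$$\frac1{P(t)}\ge\frac1{P(t_1)}+c_0(t_1-t)\qquad(t_0\le t\le t_1).$$

*Proof.* Consider a time at which $P>4/(c_0d^2)$. Since $n(t)\in L^1$, the supremum is attained at some $(a,s)$. Put $\Theta=m(a,s,t)-8\pi\in(0,M]$. Then $s=\Theta^{1/\theta}/P\le1/(c_0P)<d^2/4$.

By maximality, $\nabla_am=0$ and $m(a,4s,t)-m(a,s,t)\le(4^\theta-1)\Theta$. Also $sV^2\le(\Theta/M)^{1/\theta}\le\Theta$. Thus (3.2) gives $s\partial_tm\ge14\Theta$.

The lower right Dini derivative of $P$ is therefore at least $14P/(\theta s)\ge c_0P^2$. In particular $P$ stays above $4/(c_0d^2)$, and we can integrate this inequality. ∎

**Lemma 3.3.** Let $h\le\min(1,d^2)$ and $\Lambda\ge1$. Suppose $\|n_0\|_\infty\le\Lambda/h$, and that (B) and $V^2\le1/h$ hold on $[0,t_1]$. Put
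$$\varepsilon=\Big(h\sup_{[0,t_1]}\|n\|_\infty\Big)^{-1/2}.$$
If $\varepsilon\le c/\Lambda$, there are $t_2\in(0,t_1]$, $s_2\in[\varepsilon h/4,\varepsilon h]$ and $a_2$ such that
$$\nabla_am(a_2,s_2,t_2)=0,\qquad m(a_2,s_2,t_2)\ge8\pi-C\varepsilon^\theta .$$
The constants depend only on $\Omega,\gamma,M$.

*Proof.* Let $\ell=c_1\varepsilon^2h$. On $[\ell,\varepsilon h]$ use the barrier
$$\bar m(s)=\frac{8\pi s^\theta}{s^\theta+\lambda^\theta},$$
where $\lambda$ is the fixed multiple of $\ell$ for which $\bar m(\ell)=m_1$. Initially $m(a,s,0)\le\pi\Lambda\varepsilon<m_1$.

By Lemma 2.1 there is a first time $t_2\le t_1$ at which $m$ touches $\bar m$, say at $(a_2,s_2)$. There $\nabla_am=0$ and $\partial_tm\ge0$. A direct computation gives
$$\bar m(4s)-\bar m(s)\le\frac{4^\theta-1}{8\pi}\,\bar m(s)(8\pi-\bar m(s)).$$
If $4s_2\le\varepsilon h$, then (3.2) yields
$$0\le-\tfrac12\bar m(s_2)(8\pi-\bar m(s_2))+\varepsilon\le-c'\varepsilon^\theta+\varepsilon,$$
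which is false for small $\varepsilon$. Hence $s_2>\varepsilon h/4$, and so $\bar m(s_2)\ge8\pi-C\varepsilon^\theta$. ∎

## 4. The main estimate

**Proposition 4.1.** Let $\eta\in(0,1)$. There are $\omega_0,c_2,C_2>0$, depending only on $\Omega,\gamma,M,\eta$, such that the following holds. Let $0<t_1<T\le c_2\min(1,d^2)$, $\Lambda\ge1$ and $0<\omega\le\omega_0$. Let $n$ be a solution on $[0,t_1]$ that satisfies (B) and

- (a) $\|n_0\|_\infty\le\Lambda/T$;
- (b) $P(t)\le 1/(c_0(T-t))$;
- (c) $(T-t)V(t)^2\le\Lambda^{-1}e^{-9/\omega}\big((T-t)/T\big)^\eta$.

Then, with $h=T-t_1$,
$$h\sup_{[0,t_1]}\|n\|_\infty\le\Big(\Lambda\,e^{1/\omega}(T/h)^\omega\Big)^{C_2}. \tag{4.1}$$

*Proof.* We first choose a small $k$ and then a large $C_*$, both depending only on $M$. After that we choose $\omega_0$ small and $c_2\le k/4$. Put
$$\tau=k^{\theta/2},\qquad\delta=e^{-3/\omega}.$$
We may assume $\delta\le\omega\ll k^2$ and $C_*\omega\le\min(\theta/4,\eta/2)$. **Constants in $O(\cdot)$ and $\lesssim$ do not depend on $k$ or $\omega$.** They depend only on $M$ and on the fixed test functions.

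Let $\varepsilon$ be as in Lemma 3.3. We derive a contradiction from
$$\varepsilon^{\theta/4}\le\delta^3\Lambda^{-1}(h/T)^{C_*\omega}. \tag{4.2}$$
Since the left side of (4.1) equals $\varepsilon^{-2}$, this will prove the proposition.

### Step 1. A frame that follows the core

For $\varrho\le\sqrt{T-t}$, use (b) at the scale $s=\varrho\sqrt{T-t}$, together with $\varphi\ge1-4r^2$. This gives
$$\int_{B(a,\varrho)}n(t)\le8\pi+5M\big(\varrho/\sqrt{T-t}\big)^\theta. \tag{4.3}$$
For larger $\varrho$ the same bound is trivial.

By (4.2), Lemma 3.3 applies and provides $(a_2,s_2,t_2)$. For $t\le t_2$ let
$$s(t)=s_2+k(t_2-t)\le k(T-t).$$
A prime will denote $s\,d/dt$. Test functions supported in $r\le2/k$ are admissible in (2.1), since $T\le kd^2/4$.

Define two $C^{1,1}$ functions, equal to zero for $r\ge1$, by
$$\chi=1-5r^4+4r^5=(1-r)^2(1+2r+3r^2+4r^3),$$
$$\psi=r^2-3r^4+2r^5=r^2(1-r)^2(1+2r).$$
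With $D=B_{1/2}$, put
$$Y=\langle\chi\rangle-8\pi,\qquad J=\langle\psi\rangle,\qquad W=\langle r^3\rangle_{B_1},\qquad m_D=\langle1\rangle_D .$$
Thus $Y$ measures the excess mass of the core and $J$ its second moment. We have $\psi\ge r^2/2$ on $D$, and $m_D=8\pi+Y+O(J)$.

At time $t_2$, with centre $a_2$, (4.3) gives $\langle1\rangle_{B_1}\le8\pi+5M\varepsilon^{\theta/2}$. Since $1-\varphi\ge r^2$ on $B_1$, the lower bound in Lemma 3.3 implies
$$|Y(t_2)|+J(t_2)\le C\varepsilon^{\theta/2}. \tag{4.4}$$

We continue the centre $a(t)$ backward from $a_2$ by the constraint $\langle\nabla\varphi\rangle=0$, for as long as $t\ge 0$ and
$$|Y|\le\delta,\qquad J\le\delta^2. \tag{4.5}$$
The implicit function theorem applies because $\langle\nabla^2\varphi\rangle=-8m_D\,\mathrm{Id}+O(J)$. From now on we work on this time interval.

Since $|\nabla\varphi+8y1_D|\lesssim\min(\psi,r^3)$, the constraint gives
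$$|\langle y\rangle_D|\lesssim\min(J,W). \tag{4.6}$$
By (4.3) and (4.5), $\langle1\rangle_{B_r\setminus D}\lesssim\delta+\tau r^\theta$. Therefore
$$\langle r^{-1}\rangle_{D^c}=\int_{1/2}^\infty\langle1\rangle_{B_r\setminus D}\,\frac{dr}{r^2}\lesssim\tau. \tag{4.7}$$
By (c), $|\beta|\le\beta_*:=\sqrt s\,V$, where
$$\beta_*^2\le\delta^3\Lambda^{-1}(s/T)^\eta. \tag{4.8}$$

Finally, apply (2.1) to $f=\partial_i\varphi$, for which the left side vanishes. On $D\times D$ we have $\Gamma_f=O(|x|+|y|)$. If $|y|\ge\max(|x|,\frac12)$, then $\Gamma_f=O(1/|y|)$. Hence
$$|\alpha|\lesssim J^{1/2}+\tau+k+\beta_*\lesssim\tau. \tag{4.9}$$

### Step 2. Evolution of a general moment

Write
$$f^\sharp(y)=\frac{y\cdot\nabla f(y)}{|y|^2},\qquad Lf=\Delta f-4f^\sharp,\qquad R_f(x,y)=\Gamma_f(x,y)-f^\sharp(x)-f^\sharp(y).$$
The operator $L$ generates diffusion in the field of a point mass $8\pi$, and $Lr^j=j(j-4)r^{j-2}$.

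Let $w=w(x,y)$ be the point closest to the origin on the line through $x$ and $y$. Define
$$Q=\iint_{D\times D}|w|^2,\qquad S(y)=\frac{|y|^2\,\mathrm{Id}-2y\otimes y}{|y|^4},\qquad A_0=-\frac1{2\pi}\langle S\rangle_{D^c}.$$
The matrix $A_0$ is symmetric and traceless. It is the tidal field of the mass outside $D$, including any other bubbles.

**Claim 1.** *If $p$ is a homogeneous quartic polynomial with bounded coefficients, then*
$$\iint_{D\times D}R_p=O\big(\sqrt{QJ}+\delta J\big).$$
*For $p=r^4$ we have more precisely*
$$-\frac1{4\pi}\iint_{D\times D}R_p=\frac2\pi Q+O(\delta J).$$

Write $x=w+\xi e$ and $y=w+\tilde\xi e$, with $|e|=1$ and $e\perp w$. For $p=r^4$,
$$\Gamma_p=4(|w|^2+\xi^2+\xi\tilde\xi+\tilde\xi^2),\qquad\text{so}\qquad R_p=4x\cdot y-8|w|^2.$$
The second assertion follows from (4.6).

For general $p$, evenness gives $|p(x/|x|)-p(e)|\lesssim|w|/|x|$, and likewise for $y$. Up to errors $O(|w|(|x|+|y|))$, we therefore have
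$$\Gamma_p=4p(e)(\xi^2+\xi\tilde\xi+\tilde\xi^2),\qquad p^\sharp(x)=4p(e)\xi^2,\qquad p^\sharp(y)=4p(e)\tilde\xi^2.$$
It follows that
$$R_p=4(x\cdot y)\,p(x/|x|)+O\big(|w|(|x|+|y|)\big).$$
The first term integrates to $O(J^{3/2})$ by (4.6). The second integrates to $O(\sqrt{QJ})$ by Cauchy–Schwarz. This proves Claim 1.

**Claim 2.** *Let $f\in C^{1,1}$ vanish outside $B_1$. Suppose that on $D$*
$$f=f(0)+f_2r^2+p+g,\qquad |\nabla^ig|\lesssim r^{5-i}\quad(i\le2),$$
*where $p$ is a homogeneous quartic. Then*
$$\begin{aligned}\langle f\rangle'={}&\langle Lf\rangle-\frac1{4\pi}\iint_{D\times D}R_p+O(\tau W+\delta J)\\&+f_2\Big[32\pi-\frac{(m_D-8\pi)^2}{2\pi}+kJ+2\langle y\cdot A_0y\rangle_D+O(\beta_*J^{1/2})\Big].\end{aligned}\tag{4.10}$$

We split the double integral in (2.1) into three parts.

*Both points in $D$.* We have $|R_g|\lesssim|x||y|(|x|+|y|)$. Indeed, assume $|y|\le|x|$. If $|y|\ge|x|/2$, each term of $R_g$ is $O(|x|^3)$. Otherwise use
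$$\frac{x-y}{|x-y|^2}=\frac x{|x|^2}+O\Big(\frac{|y|}{|x|^2}\Big).$$
Since $R_{r^2}=-2$, we obtain
$$-\frac1{4\pi}\iint_{D\times D}\Gamma_f=-\frac{m_D}{2\pi}\langle f^\sharp\rangle_D+\frac{f_2m_D^2}{2\pi}-\frac1{4\pi}\iint_{D\times D}R_p+O(J^{3/2}). \tag{4.11}$$
The constant in the last term is linear in the constant that bounds $g$.

*One point in $D$.* For $x\in D$ and $y\notin D$,
$$\Gamma_f=f^\sharp(y)-\nabla f(x)\cdot\frac y{|y|^2}+2f_2\,x\cdot S(y)x+O\Big(|x|1_{B_1}(y)+\frac{|x|^3}{|y|}\Big).$$
For $|x|\le\frac14$ this is Taylor's formula. For $|x|>\frac14$ every term is $O(1/|y|)$. By (4.6), $\langle\nabla f\rangle_D=O(W)$. Using (4.7), and counting both orders, these pairs contribute
$$-\frac{m_D}{2\pi}\langle f^\sharp\rangle_{D^c}+2f_2\langle y\cdot A_0y\rangle_D+O(\tau W).$$

*No point in $D$.* Here $|\Gamma_f|\lesssim1_{B_1}(x)/|y|+1_{B_1}(y)/|x|$. The contribution is $O(\tau W)$.

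Next, $\langle f^\sharp\rangle=2f_2m_D+O(J+W)$ and $m_D-8\pi=O(\delta)$. Hence
$$\langle\Delta f\rangle-\frac{m_D}{2\pi}\langle f^\sharp\rangle+\frac{f_2m_D^2}{2\pi}=\langle Lf\rangle+f_2\Big[32\pi-\frac{(m_D-8\pi)^2}{2\pi}\Big]+O(\delta(J+W)).$$
The remaining terms of (2.1) are
$$\tfrac k2\langle y\cdot\nabla f\rangle=kf_2J+O(kW),\qquad\alpha\cdot\langle\nabla f\rangle=O(\tau W),\qquad|\langle\beta\cdot\nabla f\rangle|\lesssim\beta_*(|f_2|J^{1/2}+W).$$
Adding these contributions proves Claim 2.

### Step 3. Four moments

**Mass and second moment.** On $B_1$,
$$L\chi=20r^3,\qquad L\psi+4\chi=2r^3(5-10r+8r^2)\ge3r^3.$$
Also $(m_D-8\pi)^2\le2Y^2+O(J^2)$, and $-4Y-Y^2/\pi\ge-5Y_+$ by (4.5). The two claims give
$$Y'=20W-\frac{10}\pi Q+O(\tau W+\delta J), \tag{4.12}$$
$$J'\ge3W-5Y_++kJ+2\langle y\cdot A_0y\rangle_D-\frac6\pi Q-O(\tau W+\delta J+\beta_*J^{1/2}). \tag{4.13}$$
The tidal term and $Q$ are too large to be treated as errors. We remove them with two correctors.

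**The tidal corrector.** Let $\zeta_k$ be a smooth cutoff equal to $1$ on $\frac12\le r\le\frac1k$, supported in $\frac14\le r\le\frac2k$, with $|\nabla^i\zeta_k|\lesssim r^{-i}$. Put $A=-\frac1{2\pi}\langle\zeta_kS\rangle$. Then
$$|A-A_0|\lesssim J+k^2\lesssim k^2,\qquad|A|+|A'|\lesssim\tau .$$
To obtain the bound on $A'$, apply (2.1) to an entry $f$ of $\zeta_kS$. Let $q(y)=|y|^{-1}1_{|y|\ge1/4}$. The one-point terms are $O(q)$, and $|\Gamma_f(x,y)|\lesssim q(x)+q(y)$. By (4.7), $\langle q\rangle\lesssim J+\tau$.

Fix a smooth cutoff $\zeta$ equal to $1$ on $D$ and supported in $B_{3/4}$. Set
$$H=\langle\zeta\,r^2\,y\cdot Ay\rangle .$$
Since $A$ is traceless, $L(r^2y\cdot Ay)=-4y\cdot Ay$. Apply the two claims with $A$ frozen. The additional term containing $A'$ is $O(\tau W)$. This gives
$$|H|\lesssim\tau J,\qquad H'=-4\langle y\cdot A_0y\rangle_D+O\big(\tau W+k^2J+\sqrt{QJ}\big). \tag{4.14}$$

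**The logarithmic corrector.** Fix a smooth $\zeta_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Let
$$f=r^4\zeta_0(\omega\log r),\qquad G=\langle f\rangle .$$
The support of $f$ lies in $r\le e^{-1/\omega}\le\omega$. Since $Lr^4=0$, we have $Lf=O(\omega r^2)$. Also $f^\sharp=O(r^2)$ and $\langle|\nabla f|\rangle\lesssim\omega J$.

The remainder $g=f-r^4$ vanishes for $r\le e^{-2/\omega}$, so $|\nabla^ig|\lesssim e^{2/\omega}r^{5-i}$. The error in (4.11) is thus $O(e^{2/\omega}\delta J)=O(\omega J)$. In (2.1), the pairs outside $D\times D$ and the transport terms are $O(\langle|\nabla f|\rangle)$. Consequently
$$0\le G\le2\omega^2J,\qquad G'=\frac2\pi Q+O(\omega J). \tag{4.15}$$

### Step 4. Integration backward in time

Choose $k$ so small that the errors $O(\tau W)$ in (4.12)–(4.14) are absorbed by the positive multiples of $W$, and that $O(k^2J)\ll kJ$. Young's inequality gives
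$$(J+\tfrac12H)'\ge-5Y_++\tfrac k2J-C_3k^{-1}(Q+\beta_*^2),$$
with $C_3=C_3(M)$. Define
$$Y_1=Y+5G,\qquad J_1=J+\tfrac12H+\tfrac\pi2C_3k^{-1}G .$$
Since $\tau$ is small and $\omega\ll k^2$, we have $Y\le Y_1$ and $\frac12J\le J_1\le2J$. By (4.15) the terms containing $Q$ cancel, leaving
$$Y_1'\ge-O(\omega J),\qquad J_1'\ge-5Y_++\tfrac k4J-C_3k^{-1}\beta_*^2 .$$

Let $E=\max(Y_1,kJ_1/40)$. Whenever the second entry attains the maximum, $5Y_+\le kJ/4$. So in either case
$$E'\ge-O(\omega k^{-1}E+\beta_*^2)\qquad\text{almost everywhere}.$$
The prime equals $-ks\,d/ds$. We now fix $C_*$ as a sufficiently large multiple of $k^{-2}$. By (4.8),
$$s\frac{dE}{ds}\le C_*\omega E+C_*\delta^3\Lambda^{-1}(s/T)^\eta .$$
Integrate from $s_2\ge\varepsilon h/4$. Using (4.4), then $C_*\omega\le\min(\theta/4,\eta/2)$, and finally (4.2), we get
$$E\le C\Big(\frac{4T}{\varepsilon h}\Big)^{C_*\omega}\varepsilon^{\theta/2}+\frac{2C_*}{\eta}\frac{\delta^3}\Lambda\le C\frac{\delta^3}\Lambda .$$
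Hence
$$Y_++J\le C_4\,\delta^3/\Lambda, \tag{4.16}$$
where $C_4$ depends on $k$ and $\eta$, but not on $\omega$ or $\Lambda$.

It remains to bound $Y$ from below. Let
$$\tilde m=m(a(t),s(t)/4,t)=8\pi+Y+O(J).$$
Apply (3.1) at scale $s/4$, and add the terms from the motion of the frame. By (4.8) and (4.16),
$$\tilde m'=\frac8\pi\tilde m(\tilde m-8\pi)+O(J^{1/2}+\beta_*^2),\qquad J^{1/2}+\beta_*^2\le C\delta^{3/2}.$$
For small $\omega_0$, this forces $\tilde m'<0$ whenever $\tilde m=8\pi-\delta/2$. At time $t_2$ we have $\tilde m>8\pi-\delta/2$. So $\tilde m$ cannot reach that level backward in time, and $Y\ge-\frac34\delta$.

Both inequalities in (4.5) are now strictly improved, and $\dot a$ is bounded by (4.9). The frame therefore extends to $t=0$.

At $t=0$, (a) gives $\rho\le\Lambda$. The disc $r^2\le1/\Lambda$ then has mass at most $\pi$, whereas $m_D\ge7\pi$. Thus $J(0)\ge3\pi/\Lambda$. This contradicts (4.16) when $\omega_0$ is small. ∎

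## 5. Proofs of Theorems 2 and 3

We first record the lower bound in (1.1). If $\operatorname{div}u=0$, then
$$\partial_tn+(u+\nabla c)\cdot\nabla n-\Delta n=-n\Delta c\le n^2.$$
If $n$ becomes unbounded at $T_*$, comparison with the ODE $\dot z=z^2$ gives $\|n(t)\|_\infty\ge1/(T_*-t)$.

**Proof of Theorem 2.** Here $d=\infty$ and $V=0$. Take $\eta=\frac12$. After shifting the initial time we may assume $T_*\le c_2$. Applying Lemma 3.2 from any time at which $P>0$ shows that $P(t)\le1/(c_0(T_*-t))$ for all $t<T_*$.

Use Proposition 4.1 with $T=T_*$, $\Lambda=\max(1,T_*\|n_0\|_\infty)$ and $\omega=|\log h|^{-1/2}$. For small $h$,
$$h\|n(T_*-h)\|_\infty\le\Lambda^{C_2}e^{2C_2\sqrt{|\log h|}}\le e^{3C_2\sqrt{|\log h|}}.\qquad∎$$

**Proof of Theorem 3.** Choose $\eta\in(0,1)$ with $2\sigma(1+\eta/2)<1-\eta$. Fix $\omega\le\omega_0$ with $C_2\omega\le\eta/2$. If there is a boundary, choose $d$ so that the collar of width $5d$ misses $\Omega_0$ and has area at most $m_1/(2\Lambda_*)$. The constants below do not depend on $R$.

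Taking $a=x_0$ and $s=8M_*R^2/(M_*-8\pi)$ shows that $P(0)\ge cR^{-2}$. Also $V(0)^2\le CR^{-4\sigma}$. So for small $R$ the conditions
$$\text{(B)}\qquad\text{and}\qquad V^2\le c_0P^{1-\eta} \tag{5.1}$$
hold strictly at $t=0$. Suppose they hold on $[0,t_1]$, where $t_1<\min(T_*,T_0)$.

Since $V\ge1$, we have $P\ge1$ and hence $V^2\le c_0P$. Put $T=t_1+1/(c_0P(t_1))$. Lemma 3.2 gives $P(t_1)\ge P(0)$ and, on $[0,t_1]$,
$$P(t)\le\frac1{c_0(T-t)},\qquad T\le\frac1{c_0P(0)}\le CR^2,\qquad(T-t)V(t)^2\le(T-t)^\eta. \tag{5.2}$$
Thus (a) and (b) hold with $\Lambda=C\Lambda_*$. For small $R$, (c) holds too, because $T^\eta\le CR^{2\eta}$. Proposition 4.1 yields
$$\sup_{[0,t_1]}\|n\|_\infty\le CP(t_1)^{1+\eta/2}. \tag{5.3}$$
By (1.2) and $P(t_1)\ge cR^{-2}$,
$$V(t_1)^2\le CP(t_1)^{2\sigma(1+\eta/2)}\le\tfrac12c_0P(t_1)^{1-\eta}$$
for small $R$.

If there is a boundary, take a smooth cutoff $\xi$ equal to $0$ on the collar of width $4d$ and to $1$ outside the collar of width $5d$. A partition of unity and (2.1) give $|\frac d{dt}\int n\xi|\le CV$. By (5.2), $\int_0^{t_1}V\le CR$. The mass in (B) is therefore at most $m_1/2+CR\le\frac34m_1$.

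By continuity, (5.1) holds up to $\min(T_*,T_0)$. By (5.2), this time is at most $CR^2<T_0$. Hence $T_*\le CR^2$.

For the rate, let $t_1\uparrow T_*$ in (5.2) and use (5.3). For all $t<T_*$,
$$P(t)\le\frac1{c_0(T_*-t)},\qquad(T_*-t)V(t)^2\le(T_*-t)^\eta,\qquad\|n(t)\|_\infty\le C(T_*-t)^{-1-\eta/2}.$$
Given a small $h$, now take $\omega=|\log h|^{-1/2}$ and $T=e^{-20/(\eta\omega)}>h$. Apply Proposition 4.1 on $[T_*-T,T_*-h]$ with $\Lambda=CT^{-\eta/2}$. Hypothesis (c) holds because
$$\Lambda T^\eta=Ce^{-10/\omega}\le e^{-9/\omega}.$$
The right side of (4.1) is at most $e^{C\sqrt{|\log h|}}$, as required. ∎

## 6. The Navier–Stokes coupling

**Lemma 6.1.** Solutions of (KS)–(NS) satisfy (1.2) with $\sigma=\frac14$, where $U$ and $T_0$ depend only on $\Omega,\nu,\|\mathbf g\|_\infty,\|u_0\|_{H^2},M$. If $T_*<\infty$, the same inequality holds on all of $[0,T_*)$ with a constant depending on the solution.

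*Proof.* Let $\mathcal S(t)$ be the Stokes semigroup composed with the Leray projection. On bounded time intervals, for $1<q<\infty$ and $q\le r\le\infty$, we have the standard estimates
$$\|\mathcal S(t)f\|_r\le Ct^{-(1/q-1/r)}\|f\|_q,\qquad\|\mathcal S(t)\operatorname{div}F\|_r\le Ct^{-1/2-(1/q-1/r)}\|F\|_q .$$
Without boundary they follow from the heat kernel. For bounded domains see [G, GM]; the case $r=\infty$ follows by the Gagliardo–Nirenberg inequality. By duality, the first estimate also holds for $q=1<r<\infty$.

Let $X=\sup_{[t_0,t]}\|u\|_6$, with $t-t_0\le1$. Since $\|n\mathbf g\|_1\le CM$, Duhamel's formula gives
$$X\le C(1+\|u(t_0)\|_6)+C(t-t_0)^{1/3}X^2 .$$
By continuity,
$$X\le2C(1+\|u(t_0)\|_6)\qquad\text{if } t-t_0\le c\,(1+\|u(t_0)\|_6)^{-3}. \tag{6.1}$$
Taking $t_0=0$ defines $T_0$. Moreover,
$$\|u(t)\|_\infty\le C\|u_0\|_{H^2}+C\int_0^t\Big[(t-t')^{-5/6}\|u\|_6^2+(t-t')^{-3/4}\|n\|_{4/3}\Big]dt',$$
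and $\|n\|_{4/3}\le M^{3/4}\|n\|_\infty^{1/4}$. This proves the first assertion.

For the second it suffices to bound $\|u\|_6$ on $[0,T_*)$. The field $v=\int_0^t\mathcal S(t-t')(n\mathbf g)\,dt'$ is bounded in $L^4\cap L^6$. The difference $z=u-v$ satisfies
$$\tfrac12\tfrac d{dt}\|z\|_2^2+\nu\|\nabla z\|_2^2\le\|v\|_4(\|v\|_4+\|z\|_4)\|\nabla z\|_2 .$$
By the inequalities of Ladyzhenskaya and Gronwall, $z\in L^\infty_tL^2\cap L^2_tH^1\subset L^3_tL^6$. So $u\in L^3(0,T_*;L^6)$.

If $\|u\|_6$ were unbounded, (6.1) would force $(1+\|u(t)\|_6)^3\ge c/(T_*-t)$ near $T_*$. This is not integrable, a contradiction. ∎

**Proof of Theorem 1.** (i) Lemma 6.1 and Theorem 3 give $T_*\le CR^2$ and the upper bound in (1.1). By Lemma 6.1 and the continuation criterion, $n$ is unbounded. The lower bound then follows from the start of §5.

(ii) Suppose $T_*<\infty$. By Lemma 6.1, $N=\sup_{[0,t_1]}\|n\|_\infty$ tends to infinity as $t_1\uparrow T_*$, and $V^2\le CN^{1/2}$ on $[0,t_1]$. Apply Lemma 3.3 with $h=(CN^{1/2})^{-1}$ and $\Lambda=1$. Then $\varepsilon\to0$, so $\int n_0\ge8\pi$. ∎

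**Proof of Corollary 4.** Write the velocity as $(Ay+u_1,u_2,u_3)$, and seek a solution independent of $x$. Then $(n,u_2,u_3)$ solves (KS)–(NS) on $\mathbb R\times\mathbb T$, and this system does not contain $A$. The remaining component solves the linear equation
$$\partial_tu_1+u_2\partial_yu_1+u_3\partial_zu_1-\Delta u_1=-Au_2,$$
so it exists as long as $(n,u_2,u_3)$ does. By uniqueness of $H^2$ solutions [CWW, Appendix B], this is the three-dimensional solution. Its mass is $2\pi$ times the planar mass. Both assertions now follow from Theorem 1. ∎
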